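\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,lmodern,hyperref}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\dR}{\mathbb{R}}
\newcommand{\dE}{\mathbb{E}}
\newcommand{\dP}{\mathbb{P}}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{The electron atmosphere of a three-dimensional jellium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the classical Wigner jellium in dimension three, at an arbitrary fixed temperature, when the electrons are free to leave the background. The analysis also covers point counterions next to a hard charged wall. We prove that the particles found outside the background behave universally, however strong the coupling is inside. At distance $t$ from the edge their density is asymptotic to $2/(\beta t^2)$, which is the Gouy\,--\,Chapman law. More generally, up to macroscopic distances, all correlation functions are given by the solution of the Liouville equation $\Delta u=\ee^u$ that blows up at the edge. Linear statistics have Gaussian fluctuations at all mesoscopic and macroscopic scales, with a Debye\,--\,H\"uckel covariance. None of these limits depends on the density profile of the background.
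\end{abstract}

\maketitle
{\footnotesize\tableofcontents}

\section{Introduction}

Wigner's jellium \cite{Wig} describes the electrons of a metal as point charges moving in a fixed continu{\-}ous background of opposite sign; see \cite{Lew} for a survey. If the electrons are not confined to the background, some of them leave it and form an atmosphere around it. In dimension one, Chafa\"i, Garc\'ia-Zelada and Jung \cite{CGJ1} determined the limiting point process of these outliers at every temperature, by means of Baxter's identity. In dimension two the outliers are understood at the determinantal temperature, through the works of Jancovici \cite{Jan}, of the same three authors \cite{CGJ2}, and of Butez and Garc\'ia-Zelada \cite{BG}. At that temperature Butez, Garc\'ia-Zelada, Nishry and Wennman \cite{BGNW} proved a universality theorem: the outliers in a simply connected hole of the background depend only on the shape of the hole. All these results rest on exact formulas, and no such formula is available in dimension three.

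There is, however, an old prediction for the three-dimensional problem. Gouy \cite{Gou} and Chapman \cite{Cha} treated the charges near a charged surface in the mean-field, or Poisson\,--\,Boltzmann, approximation. For a single mobile species, their theory gives a density that decays as $2/(\beta t^2)$ with the distance $t$, whatever the charge of the surface. At strong coupling the approximation fails near the surface \cite{Net}. It has been argued that the tail should nevertheless survive at every coupling \cite{Shk,BAO}, although computations in the plane point to a different behavior there \cite{ST}. Rigorous justifications of mean-field theory and of screening require weak coupling or high temperature, see for instance \cite{Ken,BF,Imb,Lam,BL}. At arbitrary temperature in dimension three, one has local laws in the bulk \cite{AS}, upper bounds on correlation functions \cite{Th1,Th2}, and a central limit theorem in the bulk under an assumption that rules out phase transitions \cite{Ser}. We are not aware of an earlier determination of the density outside the background.

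In this work we prove the Gouy\,--\,Chapman law at every coupling, for bodies of any smooth shape, and we identify the correlations and the fluctuations of the atmosphere. No assumption is made on the phase of the system inside the body or on its surface.

We turn to the model. The Coulomb kernel of $\dR^3$ and the potential of a measure $\nu$ are
\[
 g(x)=\frac1{4\pi|x|},\qquad U_\nu=g*\nu,\qquad\text{so that}\quad \Delta U_\nu=-\nu .
\]
Let $K$, the \emph{body}, be the closure of a nonempty bounded open set with smooth boundary. It may be disconnected and may have cavities. Let $\Omega\supset K$, the \emph{container}, be a bounded open set with smooth boundary. A container is needed because $g$ vanishes at infinity, so that no background can retain the particles. We put $D=\dR^3\setminus K$, and we dilate the picture by a large factor $R$, writing $K_R=RK$ and $D_R=RD$. Fix $A\geq1$. The background $\mu$ and the region $\Lambda$ available to the particles are of one of the following two types.
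\begin{itemize}
\item[(J)] \emph{Jellium.} The measure $\mu$ is carried by $K_R$, with Lebesgue density between $1/A$ and $A$ on this set, and $\Lambda=R\Omega$.
\item[(W)] \emph{Hard charged wall.} The measure $\mu$ is carried by $\partial K_R$, with density between $1/A$ and $A$ with respect to surface measure, and $\Lambda=R\Omega\setminus K_R$.
\end{itemize}
The density of $\mu$ need only be measurable, and it may vary with $R$. We denote by $\alpha=\mu(\dR^3)$ the total charge of the background. The energy of $n$ electrons, and their law on $\Lambda^n$ at inverse temperature $\beta>0$, are
\[
 H_n=\sum_{i<j}g(x_i-x_j)-\sum_{i=1}^nU_\mu(x_i),
 \qquad
 \dd P_n=\frac{\ee^{-\beta H_n}}{\mathcal Z_n}\,\dd x_1\cdots\dd x_n .
\]
The system is neutral when $\alpha=n$. For $k\leq n$, the $k$-point correlation function is the restriction to $\Lambda^k$ of
\begin{equation}\label{eq:rho}
 \varrho_k(y_1,\dots,y_k)=\frac{n!}{(n-k)!\,\mathcal Z_n}\int_{\Lambda^{n-k}}\ee^{-\beta H_n(x_1,\dots,x_{n-k},y_1,\dots,y_k)}\,\dd x ,
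\end{equation}
a formula that makes sense for all $y_i\in\dR^3$. Throughout the paper,
\[
 t(x)=\dist(x,K_R)\qquad\text{and}\qquad \ell(x)=1+\min(t(x),R).
\]

\begin{example}[The tail in dimension one]
In the limit process of \cite[Theorem 2.6]{CGJ1}, the $k$-th electron from the right is located at $\frac2\beta\sum_{i\geq k}Z_i/(i(2\lambda-1+i))$. Here the $Z_i$ are independent standard exponential variables and $\lambda$ measures the charge imbalance. For large $k$ this position is equivalent to $2/(\beta k)$. So the density $2/(\beta t^2)$ is already present in dimension one, in the range where many electrons lie beyond $t$.
\end{example}

\begin{remark}[Coupling strength]
Dilating space by $\sigma$ multiplies $\beta$ by $\sigma$. The coupling is therefore measured by $\beta$ times the cube root of the background density in case (J), and by $\beta$ times the square root of the surface density in case (W). These numbers are arbitrary in what follows.
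\end{remark}

\subsection*{Structure of the paper}
\begin{itemize}
\item Section \ref{se:results} contains Theorems \ref{th:cor} and \ref{th:clt} and Corollaries \ref{co:gc} and \ref{co:clt}.
\item Section \ref{se:proofs} proves them. A priori bounds are obtained in Section \ref{se:apriori}. The central step, the concentration of the electric potential, is in Section \ref{se:conc}. The conclusions are drawn in Section \ref{se:end}.
\item Appendices \ref{ap:liouville} and \ref{ap:linear} collect the deterministic facts that we use about the Liouville equation and its linearization.
\end{itemize}

\section{Main results}\label{se:results}

Put $q=(n-\alpha)/R$. The atmosphere is described by the function $u\in\mathcal C^1(D)$ such that, for some constant $u_\infty$,
\begin{equation}\label{eq:liouville}
 \begin{cases}
  \Delta u=\ind_\Omega\,\ee^{u}&\text{in }D,\\
  u+2\log\dist(\cdot,K)\ \text{is bounded}&\text{near }\partial K,\\
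  u(x)=u_\infty-\beta q\,g(x)+O(|x|^{-2})&\text{as }|x|\to\infty .
 \end{cases}
\end{equation}
Solutions that blow up at the boundary go back to Bieberbach \cite{Bie}, Keller \cite{Kel} and Osserman \cite{Oss}. Proposition \ref{pr:liouville} shows that \eqref{eq:liouville} has exactly one solution. On $D_R$ we set
\[
 u_R(x)=u(x/R)-2\log R\qquad\text{and}\qquad m=\Delta u_R=\ind_{R\Omega}\,\ee^{u_R}.
\]
The function $m$ depends on the background only through $K$ and $q$.

\begin{theorem}[Correlations outside the background]\label{th:cor}
Suppose that
\begin{itemize}
\item $\beta>0$ is arbitrary and fixed;
\item the background is of type {\rm(J)} or {\rm(W)};
\item $|n-\alpha|\leq AR$.
\end{itemize}
For every $k\geq1$ there is a constant $C=C(k,\beta,A,K,\Omega)$ with the following property. If $R\geq C$, and if $y_1,\dots,y_k\in\Lambda$ satisfy $t_*=\min_it(y_i)\geq1$, then
\[
 \varrho_k(y_1,\dots,y_k)=(1+\varepsilon)\,\exp\Bigl(-\beta\sum_{i<j}g(y_i-y_j)\Bigr)\prod_{i=1}^k\frac{m(y_i)}{\beta}
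 \qquad\text{with}\quad|\varepsilon|\leq C\,t_*^{-3/5}.
\]
\end{theorem}

\begin{corollary}[Gouy\,--\,Chapman law at every coupling]\label{co:gc}
Under the same assumptions, uniformly over $y\in\Lambda$ with $t=t(y)\geq1$,
\[
 \varrho_1(y)=\frac{2}{\beta t^2}\Bigl(1+O\Bigl(t^{-3/5}+\frac tR\Bigr)\Bigr).
\]
\end{corollary}

At distance $t$ from the edge, the electrons are thus spaced by about $t^{2/3}$, and on that scale they are asymptotically independent. They still interact on the larger scale $t$, and this is visible in the fluctuations.

We call a function \emph{flat at infinity} if it equals a constant plus $O(|x|^{-2})$. If $f$ is bounded and compactly supported in $D_R$, Lemma \ref{le:linear} provides a unique bounded solution $h_f$, flat at infinity, of
\begin{equation}\label{eq:lin}
 -\Delta h_f+mh_f=mf\qquad\text{in }D_R .
\end{equation}
We define
\[
 S(f)=\sum_{i=1}^nf(x_i)-\frac1\beta\int mf
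 \qquad\text{and}\qquad
 \sigma^2(f)=\frac1\beta\int mf(f-h_f)\geq0 .
\]
The first term of $\sigma^2(f)$ is the variance for a Poisson process, and the second one accounts for screening.

\begin{theorem}[Gaussian fluctuations at every scale]\label{th:clt}
In addition to the assumptions of Theorem \ref{th:cor}, suppose that
\begin{itemize}
\item $1\leq L\leq R$;
\item $f$ is measurable, with values in $[-1,1]$;
\item the support of $f$ lies in $\{t\geq L\}$ and in a ball of radius $AL$.
\end{itemize}
There is $C=C(\beta,A,K,\Omega)$ such that for all $R\geq C$ and all $\theta\in\dR$,
\[
 \Bigl|\dE\exp\Bigl(\ii\theta\frac{S(f)}{\sqrt L}\Bigr)-\exp\Bigl(-\frac{\theta^2\sigma^2(f)}{2L}\Bigr)\Bigr|\leq C(1+|\theta|^3)L^{-1/10}.
\]
\end{theorem}

For $x,y$ in the half-space $\mathbb H=\{x\in\dR^3:x_3>0\}$, let $d=|x-y|$ and let $d_*$ be the distance from $x$ to the mirror image of $y$. We set
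\begin{equation}\label{eq:G}
 G(x,y)=\frac{(d_*-d)^2}{4\pi\,d\,d_*(d_*+d)} .
\end{equation}

\begin{corollary}[Limiting covariances]\label{co:clt}
Let $R\to\infty$ under the assumptions of Theorem \ref{th:cor}.
\begin{itemize}
\item \emph{Macroscopic scale.} Let $q$ be independent of $R$, as in the neutral case. Let $F$ be bounded, measurable and compactly supported in $D$. Then
\[
 \frac1{\sqrt R}\Bigl(\sum_{i=1}^nF\Bigl(\frac{x_i}R\Bigr)-\frac R\beta\int_\Omega F\ee^u\Bigr)
 \overset{\mathrm{Law}}{\longrightarrow}\mathcal N\Bigl(0,\frac1\beta\int_\Omega F(F-h)\ee^u\Bigr),
\]
where $h$ is the bounded solution, flat at infinity, of $\Delta h=\ind_\Omega\ee^u(h-F)$ in $D$.
\item \emph{Mesoscopic scales.} Take coordinates in which $0\in\partial K_R$ and the normal pointing into $D_R$ is $(0,0,1)$. Let $F$ be bounded, measurable and compactly supported in $\mathbb H$. If $L\to\infty$ and $L/R\to0$, then $S(F(\cdot/L))/\sqrt L$ converges in law to a centered Gaussian variable of variance
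\[
 \frac2\beta\int\frac{F(x)^2}{x_3^2}\,\dd x-\frac4\beta\iint\frac{F(x)F(y)}{x_3^2\,y_3^2}\,G(x,y)\,\dd x\,\dd y .
\]
\end{itemize}
\end{corollary}

The kernel $G$ is the Green function of $-\Delta+2/x_3^2$, the operator that underlies the one-loop theory of the double layer \cite{NO}. It decays as $d^{-5}$ parallel to the surface.

\begin{remark}[Cavities]
In a bounded component of $D$ contained in $\Omega$, the function $u$ depends on that component alone. Moreover \eqref{eq:lin} decouples over the components, so the macroscopic fluctuations in distinct components are asymptotically independent. This is a three-dimensional counterpart, valid at all temperatures, of the universality found in \cite{BGNW}.
\end{remark}

\begin{remark}[Method and sources]
Let $\lambda$ be the intensity of one electron given the others. Outside the background, $\Delta\log\lambda$ is $\beta$ times the counting measure of the electrons, which is $\lambda$ plus a noise. So $\log(\beta\lambda)$ solves a random perturbation of the Liouville equation, with boundary data about which little is known. We show that a convex moment of its deviation from $u_R$ is a subsolution of a linear equation with an inverse-square potential. This makes the influence of the boundary data decay faster than $t^{-1/2}$, the size of the fluctuations. Lemma \ref{le:KO} adapts Thoma's isotropic averaging and maximum principle \cite{Th1,Th2} to produce a bound of Keller\,--\,Osserman type. Lemma \ref{le:wall} is a positive-temperature variant of an argument of Lieb for ground states, see \cite{RS}. The last step is Stein's method applied to a Georgii\,--\,Nguyen\,--\,Zessin identity \cite{NZ}.
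\end{remark}

\begin{remark}[Limitations]
We do not expect the exponents $3/5$ and $1/10$ to be optimal. We do not treat charge imbalances much larger than $R$, nor the structure of the gas within bounded distance of the edge.
\end{remark}

\section{Proofs of main results}\label{se:proofs}

The constants $c,C>0$ may depend on $\beta,A,K,\Omega$ and on the parameters fixed in each statement. They do not depend on $R$, $n$, $\mu$ or the points considered, and $R$ is large. Note that $cR^2\leq n\leq CR^3$. We write $\|\cdot\|_p$ for the norm of $\mathrm L^p(P_n)$ and $\langle F\rangle_B$ for the average of $F$ over $B$.

Configurations are identified with counting measures, and $Y(f)=\int f\,\dd Y$. We put $X_k=\sum_{i\leq n-k}\delta_{x_i}$ and $X=X_0$. For a configuration $Y$, let
\[
 \Phi_Y=U_Y-U_\mu,\qquad I_Y=\int_\Lambda\ee^{-\beta\Phi_Y},\qquad \lambda_Y=\frac{n\,\ee^{-\beta\Phi_Y}}{I_Y}\quad\text{on }\dR^3 .
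\]
Given $X_1$, the point $x_n$ has density $\ind_\Lambda\lambda_{X_1}/n$. By exchangeability, for $F$ bounded or nonnegative,
\begin{equation}\label{eq:gnz}
 \dE\sum_{i=1}^nF(x_i,X-\delta_{x_i})=\dE\int_\Lambda F(y,X_1)\lambda_{X_1}(y)\,\dd y .
\end{equation}
We shall use two elementary properties of the geometry.
\begin{itemize}
\item[(P1)] On any ball $B(x,r)$ with $r\leq\max(2,\ell(x)/2)$, the function $\Phi_Y$ is superharmonic up to a function that is bounded by $C$ and does not depend on $Y$. Indeed, either the ball misses $K_R$, or $r\leq2$ and the part of $\mu$ inside the ball has a bounded potential.
\item[(P2)] For $x\in\overline\Lambda$ and $r\leq R$, we have $|B(x,r)\cap\Lambda|\geq cr^3$.
\end{itemize}
Finally, $\eta$ is a smooth radial probability density supported in the unit ball. We set $\eta_r=r^{-3}\eta(\cdot/r)$ and $g_r=g-g*\eta_r$. By Newton's theorem, $g_r$ is nonnegative, nondecreasing in $r$, and supported in $\overline B(0,r)$. Moreover $g*\eta_r(x)\leq C/(r+|x|)$.

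\subsection{A priori bounds}\label{se:apriori}

\begin{lemma}[Upper bound on correlations]\label{le:KO}
There is a constant $C$, independent of $k$, such that $\varrho_k(y_1,\dots,y_k)\leq\prod_{i=1}^kC\ell(y_i)^{-2}$ for all $k\leq n$ and all $y_1,\dots,y_k\in\dR^3$.
\end{lemma}

\begin{proof}
Fix $j<n$ and distinct points $y_1,\dots,y_j$. With $\varrho_0=1$, set
\[
 F(x)=\frac{\varrho_{j+1}(y_1,\dots,y_j,x)}{\varrho_j(y_1,\dots,y_j)},\qquad M=\sup_{\dR^3}\ell^2F .
\]
It suffices to show that $M\leq C$. By \eqref{eq:rho}, $F(x)=\int\ee^{-\beta\Phi_Y(x)}Q(\dd Y)$ for a finite positive measure $Q$ on configurations of $n-1$ points. In particular $M<\infty$. Also, $\ind_\Lambda F$ is the intensity of the mobile electrons when $j$ electrons are pinned at the $y_i$.

We first reduce the supremum to $\overline\Lambda$. The function $F$ is subharmonic off the support of $\mu$, and it tends at infinity to the mass $F(\infty)$ of $Q$. Let $\omega$ be the equilibrium probability measure of $R\overline\Omega$. Its potential is at most a constant $\kappa\leq C/R$, with equality on $R\overline\Omega$. Hence $\int\Phi_Y\,\dd\omega\leq\kappa(n-1-\alpha)\leq C$, and Jensen's inequality gives $F(\infty)\leq C\int F\,\dd\omega$. The maximum principle outside $R\Omega$, and inside $K_R$ in case (W), now yields $M\leq C\sup_{\overline\Lambda}\ell^2F$.

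Let $x\in\overline\Lambda$, $\ell=\ell(x)$, $r=\ell/10$ and $B=B(x,r)$. For $y\in B$, Newton's theorem and (P1) give
\[
 \Phi_Y(y)\geq\langle\Phi_Y\rangle_{B(y,4r)}+\frac cr\,Y(B(y,2r))-C .
\]
Fix $b\geq1$, and call a mobile electron \emph{crowded} if at least $br$ other electrons lie within distance $2r$ of it. By the last inequality and Jensen's inequality, the intensity of crowded electrons at $y\in B\cap\Lambda$ is at most
\[
 C\ee^{-cb}\langle F\rangle_{B(y,4r)}\leq C\ee^{-cb}M\ell^{-2}.
\]
The ball $B$ contains at most $br+1$ mobile electrons that are not crowded. By (P2),
\[
 \langle F\rangle_{B\cap\Lambda}\leq C\ell^{-2}(b+\ee^{-cb}M).
\]
The logarithm of a mixture of exponentials of subharmonic functions is subharmonic. So (P1) gives $\log F(x)\leq C+\langle\log F\rangle_B$. We use $F\leq CM\ell^{-2}$ on $B$, and Jensen's inequality on $B\cap\Lambda$, which occupies at least a fixed fraction $c'$ of $B$. This gives
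\[
 \ell^2F(x)\leq CM^{1-c'}(b+\ee^{-cb}M)^{c'}.
\]
Taking the supremum over $x$, we get $M\leq C(b+\ee^{-cb}M)$. It remains to choose $b$ large.
\end{proof}

Expanding $\prod_i(1+(\ee^{f(x_i)}-1))$, we deduce that for nonnegative $f$ and $F$ and every $p>0$,
\begin{equation}\label{eq:exp}
 \dE\,\ee^{X(f)}\leq\exp\Bigl(C\int(\ee^f-1)\ell^{-2}\Bigr),
 \qquad
 \dE\sum_iF(x_i)\,\ee^{pX(B(x_i,4))}\leq C_p\int_\Lambda F .
\end{equation}

The next lemma says that the normalization $I_Y$ hardly changes when a few electrons are added. Let $J_k\geq1$ be the supremum of $I_{X_k}/I_Y$ over the configurations $Y$ obtained by adding at most $k+1$ points to $X_k$. Conditioning on $X_k$ in \eqref{eq:rho} gives
\begin{equation}\label{eq:cond}
 \varrho_k(y_1,\dots,y_k)=\frac{n!}{(n-k)!\,n^k}\;\ee^{-\beta\sum_{i<j}g(y_i-y_j)}\;\dE\Bigl[\vartheta_k\prod_{i=1}^k\lambda_{X_k}(y_i)\Bigr].
\end{equation}
Here $\vartheta_k$ is $I_{X_k}^k$ divided by the conditional partition function of the last $k$ electrons. Integrating out these electrons one at a time shows that $1\leq\vartheta_k\leq J_k^k$.

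\begin{lemma}[Conditional intensities]\label{le:mom}
For all $k\geq0$, $p\geq1$ and $x\in\dR^3$,
\[
 \|J_k-1\|_p\leq CR^{-13/20}\qquad\text{and}\qquad\|\lambda_{X_k}(x)\|_p\leq C\ell(x)^{-2}.
\]
\end{lemma}

\begin{proof}
Fix a large integer $j\geq k$ and write $\lambda=\lambda_{X_j}$. By \eqref{eq:cond} and Lemma \ref{le:KO},
\[
 \dE\prod_{i=1}^j\lambda(y_i)\leq C_j\prod_{i=1}^j\ell(y_i)^{-2}
\]
whenever the $y_i$ are at mutual distances at least $1/(10j)$. By (P1), $\lambda(x)$ is at most $C$ times the mean of $\lambda$ on the sphere of center $x$ and radius $i\ell(x)/(10j)$, for each $i\leq j$. Multiplying these $j$ inequalities gives
\begin{equation}\label{eq:deep}
 \dE\,\lambda(x)^j\leq C_j\,\ell(x)^{-2j}.
\end{equation}
Let $\lambda_*$ be the supremum of $\lambda$ on the $1$-neighborhood of $\Lambda$. By (P1) and \eqref{eq:deep}, $\dE\lambda_*^j\leq C_jR^3$.

If $Y$ is obtained by adding at most $j+1$ points $y_i$ to $X_j$, then
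\begin{equation}\label{eq:ratio}
 \frac{I_Y}{I_{X_j}}=\frac1n\int_\Lambda\ee^{-\beta\sum_ig(\cdot-y_i)}\lambda .
\end{equation}
The probability density $\ind_\Lambda\lambda/n$ is bounded by $\lambda_*/n$, so its potential is at most $C(\lambda_*/n)^{1/3}$. On the event $\{\lambda_*\leq R^{1/20}\}$, Jensen's inequality therefore gives $\log J_j\leq C_jR^{-13/20}$.

On the complementary event we use a cruder bound. Choose $x\in\Lambda$ with $\lambda(x)\geq n/|\Lambda|\geq c/R$. The function $\log(\lambda_*/\lambda)$ is nonnegative on $B=B(x,1)$. By (P1) its mean on $B$ is at most $\log(R\lambda_*)+C$, and by (P2) its mean on $B\cap\Lambda$ is at most $C\log(R\lambda_*)$. Restricting \eqref{eq:ratio} to $B\cap\Lambda$ and applying Jensen's inequality, we obtain $J_j\leq C_j(R\lambda_*)^{C_0}$, where $C_0$ does not depend on $j$. Consequently, for $j$ large in terms of $p$,
\[
 \dE\bigl[J_j^{2p}\ind_{\lambda_*>R^{1/20}}\bigr]\leq C_jR^{2pC_0+3-(j-2pC_0)/20}\leq C_jR^{-2p}.
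\]
Thus $\|J_j-1\|_{2p}\leq C_jR^{-13/20}$. Since $J_k\leq J_j$ and $\lambda_{X_k}\leq J_j\lambda_{X_j}$, both assertions follow from this bound and \eqref{eq:deep}.
\end{proof}

The following lower bound on the intensity is all that we need to know about the strongly coupled layer at the edge.

\begin{lemma}[Lower bound at the edge]\label{le:wall}
For every $t_0>0$ there is $C$ such that
\[
 \dE\exp\Bigl(-\frac12\,(\log\lambda_X)*\eta\,(x_0)\Bigr)\leq C\qquad\text{whenever }\dist(x_0,\partial K_R)\leq t_0 .
\]
\end{lemma}

\begin{proof}
We build a barrier from part of the background. Let $\mu'$ be the restriction of $\mu$ to the $1$-neighborhood of $\partial K_R$. Then $\mu'(B(y,r))\leq Cr^2$ for all $y$ and $r$, and $\mu'(B(x_0,r))\geq cr^2$ for $2t_0+2\leq r\leq R$. For a large constant $a$, put
\[
 \nu(\dd w)=\frac a{|w-x_0|}\ind_{|w-x_0|\geq a}\,\mu'(\dd w)\leq\mu(\dd w),
 \qquad b(y)=U_\nu(x_0)-U_\nu(y).
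\]
Let $r=|y-x_0|\geq a$. The region $|w-x_0|>2r$ contributes $O(a)$ to $b(y)$, because there $|g(x_0-w)-g(y-w)|\leq Cr|w-x_0|^{-2}$. The region $|w-x_0|\leq2r$ contributes at most $Ca$ to $U_\nu(y)$, and at least $ca\log(\min(r,R)/a)-Ca$ to $U_\nu(x_0)$. For $r\leq a$, the function $b$ is bounded by a constant depending on $a$. Finally, $\nu$ has mass at least $caR$. We can thus fix $a$ so that $n-\alpha+\nu(\dR^3)>0$ and $\ee^{-\beta b(y)/2}\leq C(1+\min(|y-x_0|,R))^{-4}$. In particular
\begin{equation}\label{eq:barrier}
 \int_\Lambda\ee^{-\beta b/2}\leq C .
\end{equation}

The smooth function $V=(\Phi_X+U_\nu)*\eta$ tends to $0$ at infinity, and it is positive for large $|x|$ because the total charge is positive. Since $\nu\leq\mu$, it is subharmonic outside the closed unit balls centered at the electrons. Hence it attains its maximum at a point $y$ within distance $1$ of some $x_i$. Put $N_i=X(B(x_i,4))$. The nonnegative function $V(y)-V$ vanishes at $y$, and its Laplacian is bounded by $CN_i$ on $B(y,2)$. Harnack's inequality gives
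\[
 V(x_0)\leq V(y)\leq V(x_i)+CN_i .
\]
By (P1), $\Phi_X*\eta(x_i)\leq\Phi_{X-\delta_{x_i}}(x_i)+C$. Moreover $|U_\nu*\eta-U_\nu|\leq C$ and $I_X\leq I_{X-\delta_{x_i}}$. Therefore
\[
 \exp\Bigl(-\frac12(\log\lambda_X)*\eta\,(x_0)\Bigr)\leq\sum_{i=1}^n\ee^{CN_i}\,\ee^{-\beta b(x_i)/2}\,\lambda_{X-\delta_{x_i}}(x_i)^{-1/2}.
\]
By the Cauchy\,--\,Schwarz inequality, the expectation of the right-hand side is at most
\[
 \Bigl(\dE\sum_i\ee^{2CN_i}\ee^{-\beta b(x_i)/2}\Bigr)^{1/2}
 \Bigl(\dE\sum_i\frac{\ee^{-\beta b(x_i)/2}}{\lambda_{X-\delta_{x_i}}(x_i)}\Bigr)^{1/2}.
\]
The first factor is bounded by \eqref{eq:exp} and \eqref{eq:barrier}, and the second one by \eqref{eq:gnz} and \eqref{eq:barrier}.
\end{proof}

\subsection{Concentration of the potential}\label{se:conc}

On $D_R$ we define
\[
 v_Y=\log(\beta\lambda_Y)-u_R,\qquad v=v_X .
\]
Then $\Delta v_Y=\beta Y-m$ and $\beta\ind_\Lambda\lambda_Y=m\ee^{v_Y}$. The choice of $q$ in \eqref{eq:liouville} makes $v$ flat at infinity. On $\{t\geq1\}$, Proposition \ref{pr:liouville} gives $c\ell^{-2}\leq\ee^{u_R}\leq C\ell^{-2}$, so that by Lemma \ref{le:mom},
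\begin{equation}\label{eq:expv}
 \dE\,\ee^{pv_{X_k}(x)}\leq C_{k,p}\qquad\text{for all }p>0 .
\end{equation}

To remove the singularities of $v_Y$, we smear each charge at $y$ over the radius $r(y)=\ell(y)^{2/3}$. Let $t_0$ be a large constant. For $t(x)\geq t_0$, put
\[
 s_Y(x)=-v_Y(x)-\int_{D_R}g_{r(y)}(x-y)\,(\beta Y-m)(\dd y).
\]
Only points with $|x-y|\leq r(y)$ contribute, and for these $r(y)/r(x)$ is close to $1$. The function $s_Y$ is smooth, and
\begin{equation}\label{eq:laps}
 \Delta s_Y(x)=\int\eta_{r(y)}(x-y)\,(m-\beta Y)(\dd y).
\end{equation}

\begin{lemma}[Local oscillation]\label{le:osc}
Let $Y$ be $X$ or $X_1$. Let $t(x)\geq t_0$, $\ell=\ell(x)$ and $|y-x|\leq2r(x)$. Put $s=s_Y(x)$ and $Z=v_Y(y)+s$. There are random variables $T\geq1$ and $\Pi\geq0$ such that $\dE\,\ee^{pT}\leq C_p$ for every $p>0$, such that $\|\Pi\|_2\leq C\ell^{-1/3}$, and such that
\[
 s\geq-CT,\qquad|Z|\leq C\ell^{-1/3}(T+|s|)+\Pi,\qquad Z\leq CT+\frac{|s|}4 .
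\]
\end{lemma}

\begin{proof}
Write $r=r(x)$, $B=B(x,\ell/2)\subset D_R$ and $\tau=\ind_B(\beta Y-m)$. The function $w=v_Y+U_\tau$ is harmonic in $B$, and
\[
 -s=w(x)-\overline U,\qquad\text{where}\quad\overline U=\int g*\eta_{r(z)}(x-z)\,\tau(\dd z).
\]
Let
\[
 T=1+\sup_{B(x,\ell/4)}(v_Y)_++\int_B\frac{Y(\dd z)}{r+|z-x|}.
\]
The supremum has bounded exponential moments by \eqref{eq:expv}, since $\lambda_Y$ is subharmonic in $B$. So has the integral, by \eqref{eq:exp} and the bound $\int_B(r+|z-x|)^{-1}\dd z\leq C\ell^2$.

Since $m\leq C\ell^{-2}$ on $B$, we have $|\overline U|\leq CT$. Averaging $w$ over balls of radius $\ell/8$ shows that $w\leq CT$ on $B(x,\ell/8)$. Hence $s\geq-CT$. The gradient estimate for the nonnegative harmonic function $CT-w$ gives
\[
 |w(y)-w(x)|\leq C\frac r\ell(T+|s|)=C\ell^{-1/3}(T+|s|).
\]
Now $Z=w(y)-w(x)+\overline U-U_\tau(y)$. The potential of $\ind_Bm$ is bounded, so $\overline U-U_\tau(y)\leq CT$. This proves the last inequality if $t_0$ is large.

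Finally, $|\overline U-U_\tau(y)|\leq\Pi:=\int_B\kappa\,\dd(\beta Y+m)$, where
\[
 \kappa(z)=\frac{Cr}{(r+|z-x|)^2}+g(y-z)\ind_{|z-x|\leq Cr}.
\]
We have $\int_B\kappa\leq Cr\ell$ and $\int_B\kappa^2\leq Cr$. Lemma \ref{le:KO} thus gives $\dE\Pi^2\leq C(r/\ell)^2+Cr/\ell^2\leq C\ell^{-2/3}$.
\end{proof}

Let $\gamma_0=(\sqrt5-1)/2=0.618\ldots$ be the positive root of $\gamma(\gamma+1)=1$.

\begin{proposition}[Concentration]\label{pr:conc}
For every $\gamma\in(0,\gamma_0)$ there is $C$ such that $\dE\,v(x)^2\leq C\ell(x)^{-\gamma}$ whenever $t(x)\geq2$.
\end{proposition}

\begin{proof}
Introduce the convex function $\Theta$ and the auxiliary function $j$ given by
\[
 \Theta(s)=\ee^{s/2}-1-\frac s2,\qquad j(s)=\ee^{-s}\Theta'(s)=\frac{\ee^{-s/2}-\ee^{-s}}2 .
\]
Since $j(s)\leq s/4$ for all real $s$,
\begin{equation}\label{eq:theta}
 \Theta'(s)-j(s)\geq\frac12\Theta(s).
\end{equation}
Also $\min(1,s^2)\leq C\Theta(s)$. We study
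\[
 \Psi(x)=\dE\,\Theta(s_X(x))\qquad\text{on }\{t\geq t_0\}.
\]
For fixed $R$, the function $s_X$ and its derivatives are bounded uniformly in the configuration. So we may differentiate under the expectation, and $\Psi$ is flat at infinity. On $\{t=t_0\}$, the inequality $g_{r(y)}\geq g_1$ gives $s_X\leq-(\log\lambda_X)*\eta+C$. Lemmas \ref{le:wall} and \ref{le:osc} then show that
\begin{equation}\label{eq:bdry}
 \Psi\leq C\qquad\text{on }\{t=t_0\}.
\end{equation}

\emph{Step 1: using the conditional law of an electron.} By convexity, $\Delta\Psi\geq\dE[\Theta'(s_X)\Delta s_X]$. With \eqref{eq:laps} and \eqref{eq:gnz}, this becomes
\begin{equation}\label{eq:kato}
 \Delta\Psi(x)\geq\int\eta_{r(y)}(x-y)\,m(y)\;\dE\Bigl[\Theta'(s)-\ee^{v_{X_1}(y)}\Theta'(s^y)\Bigr]\dd y,
\end{equation}
where $s=s_X(x)$ and $s^y=s_{X_1+\delta_y}(x)$.

\emph{Step 2: the integrand.} Fix $y$ with $|x-y|\leq r(y)$, and write $\ell=\ell(x)$. Put $s'=s_{X_1}(x)$ and $Z=v_{X_1}(y)+s'$. Let $T$ and $\Pi$ be given by Lemma \ref{le:osc} with $Y=X_1$. Adding an electron at $z$ changes $s_Y(x)$ by $\beta g*\eta_{r(z)}(x-z)$ plus the change in $\log I_Y$. Therefore
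\[
 \max\bigl(|s-s'|,|s^y-s'|\bigr)\leq\delta:=\frac C{r(x)}+\log J_1,
\]
and $\|\ee^\delta-1\|_2\leq C\ell^{-13/20}$ by Lemma \ref{le:mom}. Lemma \ref{le:osc} gives $\ee^{Z-s'/2}+\ee^{-s'}\leq\ee^{CT}$. Using $|j'(z)|\leq C(1+\ee^{-z})$, we get
\begin{align*}
 \ee^{v_{X_1}(y)}\Theta'(s^y)
 &=\ee^Zj(s')+\tfrac12\ee^{Z-s'}\bigl(\ee^{s^y/2}-\ee^{s'/2}\bigr)\\
 &\leq j(s)+|\ee^Z-1|\,|j(s')|+\ee^{CT}(\ee^\delta-1).
\end{align*}
For the middle term we use
\[
 |\ee^Z-1|\leq\min(1,|Z|)\,\ee^{Z_+},\qquad|j(s')|\leq\min(1,|s'|)\max(\ee^{-s'/2},\ee^{-s'}).
\]
When $s'\geq0$, the factor $\ee^{-s'/2}$ absorbs the growth in $s'$ of the bounds of Lemma \ref{le:osc}. When $s'<0$, we have $|s'|\leq CT$. In both cases, for every $\varepsilon>0$,
\begin{align*}
 |\ee^Z-1|\,|j(s')|
 &\leq\min(1,|s'|)\,\ee^{CT}\bigl(\ell^{-1/3}+\min(1,\Pi)\bigr)\\
 &\leq\varepsilon\Theta(s)+C\delta^2+C_\varepsilon\ee^{CT}\bigl(\ell^{-2/3}+\min(1,\Pi^2)\bigr).
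\end{align*}
All exponential moments of $T$ are bounded and $2/3>13/20$. By H\"older's inequality, the last two terms have expectation at most $C_\varepsilon\ell^{-13/20}$. With \eqref{eq:theta} and \eqref{eq:kato}, we arrive at
\begin{equation}\label{eq:sub}
 \Delta\Psi\geq\overline m\,\Bigl(\bigl(\tfrac12-\varepsilon\bigr)\Psi-C_\varepsilon\ell^{-13/20}\Bigr),
 \qquad\overline m(x)=\int\eta_{r(y)}(x-y)m(y)\,\dd y .
\end{equation}

\emph{Step 3: comparison.} Since $\gamma(\gamma+1)<1$, we can choose $\varepsilon>0$ and $b<2$ with $(\frac12-\varepsilon)b>\gamma(\gamma+1)$. By Proposition \ref{pr:liouville}, we have $\overline m\geq bt^{-2}$ on $\{t_0\leq t\leq cR\}$ if $t_0$ is large and $c$ is small. Since $\gamma<13/20$, Lemma \ref{le:super} applies to \eqref{eq:bdry} and \eqref{eq:sub}, and it gives $\Psi\leq C\ell^{-\gamma}$.

We now apply Lemma \ref{le:osc} with $Y=X$ and $y=x$. We have $s^2\leq C\Theta(s)$ for $s\geq-1$, and $\dP(s<-1)\leq C\Psi$. Hence, for any $\varepsilon>0$,
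\[
 \dE s^2\leq C\Psi+C\,\dE[T^2\ind_{s<-1}]\leq C\Psi+C_\varepsilon\Psi^{1-\varepsilon}.
\]
Moreover $v(x)=Z-s$, so $\|v(x)\|_2\leq C\|s\|_2+C\ell^{-1/3}$. As $\gamma<\gamma_0$ is arbitrary, this proves the proposition for $t(x)\geq t_0$.

For $2\leq t(x)\leq t_0$, write $v=v*\eta-g_1*(\beta X-m)$. The first term is bounded in $\mathrm L^2$ by Lemma \ref{le:wall} and \eqref{eq:expv}, and the second one by Lemma \ref{le:KO}.
\end{proof}

\subsection{Proofs of Theorems \ref{th:cor} and \ref{th:clt} and of their corollaries}\label{se:end}

Both theorems rest on a linearization. If $t(y_i)\geq2$ for $1\leq i\leq k$, and $\ell_*=\min_i\ell(y_i)$, then
\begin{equation}\label{eq:linearize}
 \dE\Bigl|\exp\Bigl(\sum_iv_{X_k}(y_i)\Bigr)-1-\sum_iv(y_i)\Bigr|\leq C\ell_*^{-3/5}.
\end{equation}
Indeed, each electron has a density bounded by $C/n$, so that $\|g(y-x_i)\|_2\leq Cn^{-1/3}$ for every $y$. With Lemma \ref{le:mom}, this gives $\|v_{X_k}(y)-v(y)\|_2\leq CR^{-13/20}$. By \eqref{eq:expv}, replacing $v_{X_k}$ by $v$ in \eqref{eq:linearize} costs at most $CR^{-13/20}$.

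Put $V=\sum_iv(y_i)$ and fix $\gamma\in(3/5,\gamma_0)$. If all the $v(y_i)$ are at most $1$, then $0\leq\ee^V-1-V\leq C\sum_iv(y_i)^2$. By Proposition \ref{pr:conc}, the complementary event has probability at most $C\ell_*^{-\gamma}$. On that event we bound $\ee^V-1-V$ by $\ee^V+|V|$, and we apply H\"older's inequality with \eqref{eq:expv} and Proposition \ref{pr:conc}. This proves \eqref{eq:linearize}.

\begin{proof}[Proof of Theorem \ref{th:cor}]
The function $\dE v$ is continuous, flat at infinity, and bounded on $\{t=2\}$. By \eqref{eq:gnz} and \eqref{eq:linearize}, on $\{t>2\}$,
\[
 \Delta\dE v=m\bigl(\dE\,\ee^{v_{X_1}}-1\bigr)=m\bigl(\dE v+O(\ell^{-3/5})\bigr).
\]
Lemma \ref{le:super}, applied to $\pm\dE v$ with $a=1$ and $\gamma=3/5$, gives $|\dE v|\leq C\ell^{-3/5}$. By \eqref{eq:cond}, the factor $1+\varepsilon$ of the theorem equals
\[
 \frac{n!}{(n-k)!\,n^k}\;\dE\Bigl[\vartheta_k\exp\Bigl(\sum_iv_{X_k}(y_i)\Bigr)\Bigr].
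\]
By Lemma \ref{le:mom} and \eqref{eq:expv}, this quantity is bounded, which settles the case $t_*<2$. For the same reasons, the prefactor and $\vartheta_k$ can be replaced by $1$ at a cost $O(R^{-13/20})$. For $t_*\geq2$ we conclude with \eqref{eq:linearize} and the bound on $\dE v$, since $t\leq C\ell$ on $\Lambda$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:gc}]
By Proposition \ref{pr:liouville}, $m=2t^{-2}(1+O(t/R))$ on $\Lambda\cap D_R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:clt}]
We may assume that $L\geq6$. Write $h=h_f$ and $S=S(f)$. Let $\chi$ be a smooth function of $t$, with values in $[0,1]$, equal to $0$ for $t\leq3$ and to $1$ for $t\geq4$. Put $\xi=f-\chi h$. Since $\int m|f|\leq CL$, Lemma \ref{le:linear} gives
\begin{equation}\label{eq:xi}
 |\xi|\leq2,\qquad\int_{t\geq2}m\,(|h|+|\xi|)\,\ell^{-3/5}\leq CL^{2/5},\qquad\int m|\xi|\leq CR .
\end{equation}
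We test $\Delta v=\beta X-m$ against $\chi h$. There is no boundary term at infinity, because $v$ and $h$ are harmonic there and flat. Using \eqref{eq:lin}, we obtain
\begin{equation}\label{eq:S}
 \beta S=\beta X(\xi)-\int m\xi(1+v)+\mathcal E,\qquad\mathcal E=\int v\,(2\nabla\chi\cdot\nabla h+h\Delta\chi).
\end{equation}
On $\{2\leq t\leq5\}$ we have $\Delta h=mh$ with $c\leq m\leq C$, and $\dE|v|\leq C$. Interior gradient estimates and \eqref{eq:xi} give
\[
 \dE|\mathcal E|\leq C\int_{2\leq t\leq5}|h|\leq CL^{2/5}.
\]

Let $e=\exp(\ii\theta S/\sqrt L)$, $e'=\exp(\ii\theta(S-f(x_n))/\sqrt L)$ and $v'=v_{X_1}$. By \eqref{eq:gnz},
\begin{equation}\label{eq:stein}
 \beta\,\dE[eX(\xi)]=\dE\Bigl[e'\int m\xi\,\ee^{v'}\Bigr]+\dE\Bigl[e'\int m\xi\,\ee^{v'}\bigl(\ee^{\ii\theta f/\sqrt L}-1\bigr)\Bigr].
\end{equation}
By Lemma \ref{le:KO}, $\|f(x_n)\|_2^2\leq CL/n$. Hence $\|e-e'\|_2\leq C|\theta|/\sqrt n\leq C|\theta|/R$. With \eqref{eq:expv}, \eqref{eq:linearize} and \eqref{eq:xi}, the first term on the right of \eqref{eq:stein} equals
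\[
 \dE\Bigl[e\int m\xi(1+v)\Bigr]+O\bigl(|\theta|+L^{2/5}\bigr).
\]
In the second term the integral runs over the support of $f$. There $\xi=f-h$, and $\dE|\ee^{v'}-1|\leq CL^{-3/10}$ by \eqref{eq:linearize} and Proposition \ref{pr:conc}. Expanding the exponential, this term equals
\[
 \frac{\ii\theta}{\sqrt L}\,\beta\sigma^2(f)\,\dE e+O\bigl(\theta^2+|\theta|L^{1/5}\bigr).
\]
Inserting these estimates in \eqref{eq:S}, we find that $\psi(\theta)=\dE e$ satisfies
\[
 \psi'(\theta)=\frac{\ii}{\sqrt L}\,\dE[eS]=-\frac{\theta\sigma^2(f)}L\,\psi(\theta)+O\bigl((1+\theta^2)L^{-1/10}\bigr).
\]
Since $\psi(0)=1$ and $\sigma^2(f)\geq0$, the theorem follows by integration.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:clt}]
The macroscopic statement is Theorem \ref{th:clt} with $L=cR$, after a change of variables.

In the mesoscopic case, let $f=F(\cdot/L)$. We must find the limit of $\sigma^2(f)/L$. By Proposition \ref{pr:liouville}, $L^2m(Lx)\to2/x_3^2$ locally uniformly in $\mathbb H$. The functions $h_f(L\,\cdot)$ are bounded by $\sup|F|$. By elliptic estimates they are precompact for locally uniform convergence, and every limit point is a bounded solution of
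\[
 -\Delta h+\frac2{x_3^2}h=\frac2{x_3^2}F\qquad\text{in }\mathbb H .
\]
Such a solution is unique by the maximum principle. Indeed, $(1+x_1^2+x_2^2+2x_3^2)/x_3$ is a positive solution of the homogeneous equation that tends to infinity at $\partial\mathbb H$ and at infinity.

In terms of the hyperbolic Laplacian of $\mathbb H$,
\[
 -\Delta+2x_3^{-2}=x_3^{-5/2}\bigl(-\Delta_{\mathrm{hyp}}+\tfrac54\bigr)x_3^{1/2}.
\]
The Green function of $-\Delta_{\mathrm{hyp}}+\frac54$ is $\ee^{-3\rho/2}/(4\pi\sinh\rho)$, where $\rho$ is the hyperbolic distance. Dividing it by $\sqrt{x_3y_3}$, and using $\sinh(\rho/2)=d/(2\sqrt{x_3y_3})$ and $d_*^2-d^2=4x_3y_3$, gives \eqref{eq:G}. Since $G(x,y)\leq g(x-y)$, the function $\int G(\cdot,y)\,2F(y)y_3^{-2}\,\dd y$ is the bounded solution. The formula for the variance follows.
\end{proof}

\appendix

\section{The Liouville equation}\label{ap:liouville}

\begin{lemma}[Maximum principle]\label{le:max}
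Let $O\subset\dR^3$ be an open set whose complement is compact and contains a ball. Let $Z$ be continuous on $\overline O$ and flat at infinity. If $Z\leq0$ on $\partial O$ and $\Delta Z\geq0$ on $\{Z>0\}$, then $Z\leq0$.
\end{lemma}

\begin{proof}
The function $Z_+$ is subharmonic in $O$ and vanishes on $\partial O$. Hence $Z_+\leq Z_+(\infty)(1-p)$, where $p(x)$ is the probability that Brownian motion started at $x$ leaves $O$. For large $x$ we have $p(x)\geq c/|x|$. Since $Z_+$ is flat at infinity, this forces $Z_+(\infty)=0$.
\end{proof}

\begin{proposition}[The limiting profile]\label{pr:liouville}
Problem \eqref{eq:liouville} has a unique solution. Write $\delta=\dist(\cdot,K)$. Uniformly for $|q|\leq A$, the solution is bounded on $\{\delta\geq\varepsilon\}$ for each $\varepsilon>0$, and $\ee^u=2\delta^{-2}(1+O(\delta))$ near $\partial K$.
\end{proposition}

\begin{proof}
Pick $x_*$ in the interior of $K$. Choose $u_0$ smooth on $D$, equal to $\log(2/\delta^2)$ near $\partial K$ and to $-\beta q\,g(\cdot-x_*)$ outside a compact subset of $\Omega$. Put $m_0=\ind_\Omega\ee^{u_0}$ and $F=m_0-\Delta u_0$. Then $|F|\leq C\ind_\Omega/\delta$. Problem \eqref{eq:liouville} asks for a bounded function $w=u-u_0$, flat at infinity, such that
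\[
 \Delta w=m_0(\ee^w-1)+F\qquad\text{in }D .
\]
A large constant $M$ is a supersolution. To get a subsolution, take $C_1>0$ with $C_1\geq F-m_0/2$ on $D$. Choose $C_2$ so that $\nu=C_2\ind_K-C_1\ind_{\Omega\setminus K}$ has integral zero. Then $U_\nu$ is bounded and flat at infinity, and $U_\nu-M$ is a negative subsolution for $M$ large.

For small $\varepsilon$, we solve the equation on $\{\delta>\varepsilon\}$ with zero boundary values. To do so we continue the exponential affinely beyond $M$, and we minimize the associated convex functional over all functions with square-integrable gradient that vanish on $\{\delta=\varepsilon\}$. The value at infinity is free, so the minimizer has zero flux at infinity, hence is flat. By Lemma \ref{le:max} it lies between $U_\nu-M$ and $M$. Letting $\varepsilon\to0$ along a subsequence gives a bounded solution on $D$ that is flat at infinity.

Near $\partial K$, any bounded solution satisfies $\Delta w=aw+F$ with $a\geq c\delta^{-2}$. In a thin enough collar, $C\delta+\varepsilon\delta^{-\gamma}$ is a supersolution of the linear equations satisfied by $\pm w$, for $C$ large, $\gamma>0$ small and any $\varepsilon>0$. Comparing and letting $\varepsilon\to0$ gives $|w|\leq C\delta$. This proves the expansion. The difference of two solutions thus vanishes at $\partial K$, and uniqueness follows from Lemma \ref{le:max}.
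\end{proof}

\section{The linearized equation}\label{ap:linear}

We write $t_R=\min(t,R)$.

\begin{lemma}[Decay away from the edge]\label{le:super}
Let $\gamma\in(0,1)$, $t_0\geq0$, and $a,b,\varepsilon>0$ with $ab>\gamma(\gamma+1)$. Let $\widetilde m\geq0$ be a function on $O=\{t>t_0\}$ such that $\widetilde m\geq bt^{-2}$ wherever $t\leq\varepsilon R$. There is a smooth function $W$ on $D_R$, constant near infinity, such that
\[
 c\,t_R^{-\gamma}\leq W\leq C\,t_R^{-\gamma}\qquad\text{and}\qquad-\Delta W+a\widetilde mW\geq c\,\widetilde m\,t_R^{-\gamma}\quad\text{on }O .
\]
Suppose in addition that $t_0>0$. If $Z$ is continuous on $\overline O$ and flat at infinity, with $Z\leq C$ on $\partial O$ and $\Delta Z\geq\widetilde m(aZ-C\ell^{-\gamma})$ on $O$, then $Z\leq C'\ell^{-\gamma}$.
\end{lemma}

\begin{proof}
We may decrease $\varepsilon$. Then $t$ is smooth on $\{0<t<2\varepsilon R\}$, and
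\[
 \Delta t^{-\gamma}=\gamma(\gamma+1)\,t^{-\gamma-2}\,(1+O(t/R))
\]
there. Let $\chi$ be a smooth cutoff with values in $[0,1]$, equal to $1$ on $[0,\varepsilon/2]$ and to $0$ on $[\varepsilon,\infty)$. Take
\[
 W=\chi(t/R)\,t^{-\gamma}+BR^{-\gamma}.
\]
For $t\leq\varepsilon R/2$, the inequality follows from $ab>\gamma(\gamma+1)$ if $\varepsilon$ is small. For $\varepsilon R/2\leq t\leq\varepsilon R$, we have $|\Delta W|\leq CR^{-\gamma-2}$ with $C$ independent of $B$, and $\widetilde m\geq cR^{-2}$, so it suffices to take $B$ large. For $t\geq\varepsilon R$, the function $W$ is constant. The last assertion is Lemma \ref{le:max} applied to $Z$ minus a large multiple of $W$.
\end{proof}

By Proposition \ref{pr:liouville}, the function $\widetilde m=m$ satisfies the assumption of this lemma for any $b<2$, with $t_0=0$.

\begin{lemma}[Screened potential]\label{le:linear}
Let $f$ be bounded, measurable and compactly supported in $D_R$. Then \eqref{eq:lin} has a unique bounded solution $h_f$ that is flat at infinity. It satisfies $|h_f|\leq\sup|f|$, $\sigma^2(f)\geq0$, and
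\[
 \int m\,|h_f|\,t_R^{-3/5}\leq C\int m\,|f|\,t_R^{-3/5}.
\]
\end{lemma}

\begin{proof}
Let $W$ be given by Lemma \ref{le:super} with $\widetilde m=m$, $a=1$ and $\gamma=3/5$. It blows up at $\partial K_R$. By Lemma \ref{le:max}, a bounded solution of the homogeneous equation that is flat at infinity is dominated in absolute value by every positive multiple of $W$. This gives uniqueness.

For small $\varepsilon$, let $h^\varepsilon$ be the solution on $\{t>\varepsilon\}$ that has zero boundary values and is flat at infinity. It is obtained by minimization, as in Proposition \ref{pr:liouville}. Lemma \ref{le:max} gives $|h^\varepsilon|\leq\sup|f|$, so a subsequence converges locally uniformly to a solution $h_f$. Testing the equation against $h^\varepsilon$ gives
\[
 \int mf(f-h^\varepsilon)=\int m(f-h^\varepsilon)^2+\int|\nabla h^\varepsilon|^2\geq0,
\]
hence $\sigma^2(f)\geq0$.

For the last bound we may assume $f\geq0$, by linearity. Then $h^\varepsilon\geq0$, and its outward normal derivative on $\{t=\varepsilon\}$ is nonpositive. Green's formula, which has no term at infinity, gives
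\[
 c\int m\,h^\varepsilon\,t_R^{-3/5}\leq\int h^\varepsilon(-\Delta W+mW)\leq\int Wmf .
\]
We conclude with Fatou's lemma.
\end{proof}

\end{document}
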